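\documentclass[11pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newcommand{\Lacki}{\L\k{a}cki}
\newcommand{\size}{\operatorname{size}}
\newcommand{\parity}{\operatorname{par}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathcal{T}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{Gomory--Hu Trees of Directed Planar Graphs in Near-Linear Time
via Antipodal Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an $n$-node directed planar graph with nonnegative real edge
weights. The connectivity of two nodes is the least weight of a set of
edges whose removal leaves them in different strongly connected
components. As with the Gomory--Hu tree of an undirected graph, a single
weighted tree records the connectivities of all pairs. Its lightest edge
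gives the weight of a global minimum cut, and it displays the
$k$-edge-connected components for every $k$. Published algorithms yield
this tree in $O(n^2\log n)$ time, or in $\tilde O(n^{13/7})$ time for
polynomially bounded integer weights. We compute it in $O(n\log^5 n)$
time by a Monte Carlo algorithm. Near-linear time was known for undirected
planar graphs, whose minimum cuts can be chosen not to cross. In directed
graphs they may have to cross. We replace the noncrossing structure by a
Borsuk--Ulam type property of shortest separating cycles, which lets us
list in near-linear time $O(n\log n)$ cycles of the dual graph that
include an optimal cut for every pair of nodes.
\end{abstract}

\section{Introduction}

Let $G$ be an $n$-node simple directed graph with nonnegative edge weights
$w$. In this paper a path may visit a node more than once, and a
\emph{cycle} is a path that ends where it starts. For a set $X$ of nodes,
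let $c(X)$ be the total weight of the edges leaving $X$. Set $X$
\emph{separates} nodes $s$ and $t$ if it contains exactly one of them. Let
$\lambda(s,t)$ be the weight of a minimum $st$-cut. The
\emph{connectivity} of distinct nodes $s$ and $t$ is
\[
\mu(s,t)=\min\{\lambda(s,t),\lambda(t,s)\}
        =\min\{c(X): X\text{ separates $s$ and $t$}\}.
\]
A set attaining the last minimum is \emph{optimal} for $s$ and $t$.
\begin{itemize}
\item
The \emph{minimum-cut problem} asks for the smallest connectivity of any
pair. For directed planar graphs, Liang and Lu~\cite{LL} solved it in
$O(n\log n\log\log n)$ time, and Mozes, Nikolaev, Nussbaum, and
Weimann~\cite{MNNW} in $O(n\log\log n)$ time. For general directed graphs,
Fleischmann, Li, Saranurak, and Wang~\cite{FLSW} recently gave a
randomized almost-linear-time algorithm.

\item
The \emph{all-pairs connectivity problem} asks for every $\mu(s,t)$.
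Schnorr~\cite{Schnorr} showed that the answer fits in a
\emph{flow-equivalent tree}: an undirected weighted tree on the nodes of
$G$ in which the lightest edge between any $s$ and $t$ has weight
$\mu(s,t)$. This is the directed counterpart of the tree of Gomory and
Hu~\cite{GH}. For example, if $w(v_1v_2)=1$, $w(v_2v_3)=5$, $w(v_3v_1)=2$,
and $w(v_3v_2)=3$, then the path $v_1v_2v_3$ with weights $1$ and $4$ is
such a tree. Deleting the tree edges lighter than $k$ leaves the
\emph{$k$-edge-connected components} of $G$, i.e., the maximal node sets
in which every pair has connectivity at least $k$.
\end{itemize}
For undirected planar graphs, Borradaile, Sankowski, and
Wulff-Nilsen~\cite{BSW} solved the second problem in $O(n\log^4 n)$ time.
Their algorithm, like that of Gomory and Hu, maintains a family of
pairwise noncrossing minimum cuts. Bencz\'ur~\cite{Benczur} showed that
directed graphs need not have such a family. We know of no algorithm
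designed for the directed planar case. The method of Cheng and
Hu~\cite{CH} uses $n-1$ optimal sets, so it takes $O(n^2\log n)$ time with
the maximum-flow algorithm of Borradaile and Klein~\cite{BK}. For
polynomially bounded integer weights, $\tilde O(n)$ queries to the oracle
of Karczmarz~\cite{Karczmarz} give $\tilde O(n^{13/7})$ time. We show that,
up to logarithmic factors, all pairs cost no more than one.

\begin{theorem}\label{thm:main}
A Monte Carlo algorithm takes $O(n\log^5 n)$ time to compute, with high
probability, a flow-equivalent tree of an $n$-node simple directed planar
graph with nonnegative real edge weights.
\end{theorem}

The algorithm only adds, subtracts, and compares weights. ``With high
probability'' means with probability at least $1-n^{-a}$ for any
prescribed constant $a$. After the tree's edges are sorted, a
lowest-common-ancestor structure of size $O(n)$ reports any $\mu(s,t)$ in
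$O(1)$ time.

The theorem is unlikely to extend to all sparse graphs. Adding an edge of
infinite weight from every node to $s$ makes $\mu(s,t)=\lambda(s,t)$ for
all $t$. Krauthgamer and Trabelsi~\cite{KT} proved that computing these
values in sparse directed graphs needs $n^{2-o(1)}$ time under the strong
exponential time hypothesis.

\subsection*{Related work}

\Lacki, Nussbaum, Sankowski, and Wulff-Nilsen~\cite{LNSW} computed
$\lambda(s,t)$ for one source $s$ and all sinks $t$ of a directed planar
graph in $O(n\log^3 n)$ time. They also showed that $\lambda$ can take
$\Theta(n^2)$ distinct values there, so no tree can record the ordered
values. For general unweighted directed graphs with $m$ edges, Nagamochi
and Watanabe~\cite{NW} found the $k$-edge-connected components for one
given $k$ in $O(mn\min\{k,n,\sqrt m\})$ time. See Georgiadis, Kipouridis,
Kosinas, Papadopoulos, and Parotsidis~\cite{GKKPP} for the faster
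algorithms known in special cases such as $k\le 3$. Gomory--Hu trees of
general undirected graphs can be built in almost-linear time~\cite{ALPS}.

Several of our tools come from earlier work. Distance tables for the
inside and the outside of each piece of a recursive decomposition are used
in~\cite{BSW,LNSW}. They rest on~\cite{FR,Klein,MW}. Searching among
cycles made of shortest paths goes back to Horton~\cite{Horton}.
Lemma~\ref{lem:tight} is a form of Thomassen's three-path
argument~\cite{Thomassen}, and Erickson~\cite{Erickson} used double covers
to find nontrivial directed cycles on surfaces. Random pivots for cut
trees appear in Abboud, Krauthgamer, and Trabelsi~\cite{AKT}. Our random
labels are in the spirit of Pritchard and Thurimella~\cite{PT}.

\subsection*{Technical overview and outline}

We decompose the triangulated input recursively and merge the trees of
sibling pieces from the bottom up. Section~\ref{sec:pairs} reduces each
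merge to $O(\log^2 n)$ batches of connectivity queries. The pairs in a
batch are \emph{independent}: two nodes of the same pair are better
connected than two nodes of different pairs.

Section~\ref{sec:list} shows that an optimal set for one pair of a batch
separates no other pair of the batch. Suppose that we have a short list of
dual cycles containing the optimal cycle of every pair. A random label
then identifies the cycles that separate exactly one pair, and a single
pass over the list answers the whole batch. Section~\ref{sec:pieces}
supplies the decomposition and its distance tables.

Section~\ref{sec:antipodal} builds the list. A node $x$ and an edge $e$ of
a cycle are \emph{antipodal} if the cycle consists of a shortest path from
$x$ to $e$, the edge $e$, and a shortest path back. We prove that,
whatever heights are given to the edges of an optimal cycle, some
antipodal pair lies at a common height. We choose the heights by ordering
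the pieces between $s$ and $t$. As a result, $e$ lies in a piece or hole
$K$ and $x$ is a boundary node at the same place in the decomposition. For
fixed $x$ and $K$ there are quadratically many ways to pass through $K$.
One minimum spanning forest on these passages serves all pairs $s,t$ at
once, and the Monge property lets us find it without reading all of them.
Section~\ref{sec:remarks} lists open problems.

\section{Reduction to independent pairs}\label{sec:pairs}

Call the nodes of the input graph \emph{terminals}, and assume $n\ge3$. By
adding edges of weight zero, we make $G$ a simple plane triangulation that
is \emph{bidirected}, i.e., each edge comes with its reverse. Next we put
a new node in every face and join it to the three corners by edges of
weight zero in both directions. Each terminal $s$ picks an old edge
leaving $s$, and the new triangle on the left of that edge is the
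\emph{home} of $s$. Distinct terminals have distinct homes. The graph has
$O(n)$ nodes, and the connectivities of terminals are unchanged.

We replace each weight $w(e)$ by the pair $(w(e),\rho(e))$, where the
$\rho(e)$ are independent uniform integers in a polynomially large range
$\{1,\ldots,Q\}$. Pairs are added coordinatewise and compared
lexicographically. All weights are now positive, and the first coordinate
of a new connectivity is the old connectivity. The next lemma is a variant
of the isolation lemma~\cite{MVV}.

\begin{lemma}\label{lem:generic}
With high probability the following holds. If $X$ is optimal for some
pair, $Y$ is optimal for some pair, and $c(X)=c(Y)$, then $X=Y$.
\end{lemma}

\begin{proof}
Suppose that $X\ne Y$ violate the statement. Since $G$ is connected and
bidirected, some edge $e$ leaves exactly one of them, say $X$. Let
$\alpha$ be the least value of $c(X')-w(e)$ over the sets $X'$ that
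separate the first pair and that $e$ leaves. Let $\beta$ be the least
value of $c(Y')$ over the sets $Y'$ that separate the second pair and that
$e$ does not leave. Then $\alpha+w(e)=\beta$. Neither $\alpha$ nor $\beta$
depends on $\rho(e)$, so this equation has probability at most $1/Q$.
There are $O(n^5)$ choices of $e$ and the two pairs.
\end{proof}

We assume the conclusion of Lemma~\ref{lem:generic} from now on. Let
$p,u,v$ be distinct nodes. A set separating $u$ and $v$ separates $p$ from
one of them. Thus $\mu(u,v)\ge\min\{\mu(p,u),\mu(p,v)\}$, and the same
holds with the three nodes permuted. It follows that
\begin{align}
\mu(p,u)\ne\mu(p,v)&\ \Longrightarrow\
   \mu(u,v)=\min\{\mu(p,u),\mu(p,v)\},\label{eq:unequal}\\
\mu(p,u)=\mu(p,v)&\ \Longrightarrow\ \mu(u,v)>\mu(p,u).\label{eq:equal}
\end{align}
The inequality in~\eqref{eq:equal} is strict because otherwise one set
would separate all three pairs, by Lemma~\ref{lem:generic}.

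Two triangles are \emph{adjacent} if they share a side. A \emph{piece} is
a nonempty set $R$ of triangles that is connected under adjacency. The
\emph{holes} of $R$ are the connected components of the remaining
triangles. Let $b(R)$ be the number of sides shared by a triangle in $R$
and a triangle outside $R$.

\begin{lemma}\label{lem:decomposition}
It takes $O(n\log n)$ time to compute a binary tree $\T$ of pieces with
the following properties. The root consists of all triangles, each leaf is
one triangle, and each other piece is the disjoint union of its two
children. The height is $O(\log n)$, each piece has $O(1)$ holes, and
$\sum_{R\in\T}(|R|+b(R)^2)=O(n\log n)$.
\end{lemma}

For $N\in\T$, let $\size(N)$ be the sum of $|R|+b(R)^2$ over the pieces
$R$ in the subtree rooted at $N$. By Lemma~\ref{lem:decomposition},
\begin{equation}\label{eq:size}
\sum_{N\in\T}\size(N)=O(n\log^2 n).
\end{equation}
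A terminal \emph{belongs} to each piece that contains its home. A pair of
terminals \emph{straddles} $N$ if they belong to different children of
$N$. Disjoint pairs $(s_1,t_1),\ldots,(s_k,t_k)$ are \emph{independent} if
\[
\mu(s_i,s_j)<\min\{\mu(s_i,t_i),\mu(s_j,t_j)\}\qquad\text{for all }i\ne j.
\]

\begin{lemma}\label{lem:batch}
After $O(n\log^4 n)$ time of preprocessing, given a piece $N\in\T$ and
independent pairs straddling $N$, it takes $O(\size(N)\log n)$ time to
compute the connectivities of all these pairs with high probability.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each $N\in\T$, from the leaves up, we compute a weighted tree on the
terminals belonging to $N$ whose path minima are their connectivities in
$G$. We preprocess it in $O(|N|\log n)$ time to report path minima in
$O(\log n)$ time. A leaf has at most one terminal. So let $N$ be a piece
whose children have been processed.

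We maintain a partition of the terminals of $N$ into \emph{groups},
starting with a single group. In each \emph{round}, every group $U$ with
$|U|\ge2$ picks a uniformly random \emph{pivot} $p\in U$ and computes
$\mu(p,u)$ for all $u\in U\setminus\{p\}$, as described below. It is then
replaced by $\{p\}$ and the nonempty sets
$L_\alpha=\{u\in U\setminus\{p\}:\mu(p,u)=\alpha\}$. We join $p$ to an
arbitrary node of each $L_\alpha$ by a tree edge of weight $\alpha$. The
rounds end when all groups are singletons.

By~\eqref{eq:equal}, any two nodes of $L_\alpha$ have connectivity greater
than $\alpha$. By~\eqref{eq:unequal}, a node of $L_\alpha$ and a node of
$L_\beta$ with $\alpha<\beta$ have connectivity $\alpha$. Induction on
$|U|$ now shows that the resulting tree has the required path minima.
Induction on the rounds gives the following invariant:
\begin{quote}\em
For distinct groups $U$ and $U'$, the connectivity of a node of $U$ and a
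node of $U'$ is less than that of any two nodes of $U$ and less than that
of any two nodes of $U'$.
\end{quote}
Hence pairs chosen within distinct groups are independent.

To bound the number of rounds, fix $u\in U$. List $u$ first and then the
other nodes $v$ of $U$ by nonincreasing $\mu(u,v)$. If $p\ne u$, then
by~\eqref{eq:equal} the next group of $u$ contains only nodes listed
before $p$. So the group of $u$ shrinks by a factor of two with
probability at least $1/2$. With high probability there are $O(\log n)$
rounds.

It remains to compute $\mu(p,u)$. If $u$ and $p$ belong to the same child
of $N$, we read it from that child's tree. Let $Y$ consist of the nodes of
$U$ belonging to the other child. While $Y\ne\varnothing$, we perform the
following \emph{step}. Pick a uniformly random $t\in Y$ and query
$\alpha=\mu(p,t)$. For each $u\in Y\setminus\{t\}$, read $\mu(t,u)$ from
the child's tree. If it differs from $\alpha$, then~\eqref{eq:unequal}
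gives $\mu(p,u)$. Replace $Y$ by the set of those $u\ne t$ with
$\mu(t,u)=\alpha$. By~\eqref{eq:equal}, each of them has
$\mu(p,u)>\mu(p,t)$. So $Y$ shrinks by a factor of two with probability at
least $1/2$, and with high probability $O(\log n)$ steps suffice.

All groups take their steps simultaneously. The queries of one step are
independent pairs straddling $N$, so Lemma~\ref{lem:batch} answers them
together. Piece $N$ thus costs $O(\size(N)\log^3 n)$ time, and the theorem
follows from~\eqref{eq:size}. We abort in the unlikely event that this
time bound is exceeded.
\end{proof}

Lemma~\ref{lem:batch} is proved in Section~\ref{sec:list}, and
Lemma~\ref{lem:decomposition} in Section~\ref{sec:pieces}.

\section{Reduction to a list of candidate cycles}\label{sec:list}

Let $H$ be the dual of $G$ with every edge subdivided once. Its nodes are
the triangles of $G$ and the \emph{midpoints} of their sides. Each
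triangle is joined in both directions to its three midpoints, and the
faces of $H$ are the nodes of $G$. An edge $uv$ of $G$ corresponds to the
two-edge path of $H$ that crosses it with $u$ on the left. Each of these
two edges gets weight $w(uv)/2$. (Doubling all weights avoids the
division.) A simple cycle of $H$ with more than two edges then has weight
$c(X)$, where $X$ is the set of faces on its left.

For a piece or hole $K$, let $H[K]$ consist of the triangles of $K$, their
midpoints, and the edges between them. The \emph{boundary nodes} of $K$
are the midpoints between a triangle in $K$ and a triangle outside $K$.
Each has one neighbor in $H[K]$.

Fix terminals $s\ne t$ and a simple $st$-path of $G$. For each edge of
this path, mark one of the two halves of its dual edge, in both
directions. The \emph{parity} $\parity(P)$ of a path $P$ of $H$ is the
number of times it uses marked edges, modulo two. A cycle with two edges
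is even. A longer simple cycle is odd if and only if $s$ and $t$ lie on
different sides of it.

\begin{lemma}\label{lem:duality}
Up to the choice of its first node, $H$ has exactly one odd cycle $C(s,t)$
of minimum weight. It is simple, it has weight $\mu(s,t)$, and the faces
on its left form the optimal set for $s$ and $t$.
\end{lemma}

\begin{proof}
An odd cycle decomposes into simple cycles, one of which is odd. Since
weights are positive, the cycle has weight at least $\mu(s,t)$, with
equality only if it is simple and has an optimal set on its left. That set
is unique by Lemma~\ref{lem:generic}. Conversely, the duals of the edges
leaving the optimal set decompose into cycles whose parities sum to one.
One of them is odd and has weight at most $\mu(s,t)$.
\end{proof}

This section derives Lemma~\ref{lem:batch} from the next two lemmas. The
first of them is proved in Section~\ref{sec:antipodal}.

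\begin{lemma}\label{lem:list}
It takes overall $O(n\log^4 n)$ time to compute, for each nonleaf
$N\in\T$, an implicit list $\W(N)$ of $O(\size(N))$ cycles of $H$, each
with $O(n)$ edges, together with their weights, such that the following
statements hold.
\begin{enumerate}
\item\label{list:complete}
If $s$ and $t$ straddle $N$, then $C(s,t)\in\W(N)$.
\item\label{list:labels}
Given $O(\log n)$-bit integer labels on the edges of $H[N]$, with label
zero on all other edges, it takes $O(\size(N)\log n)$ time to compute the
sum of the labels along every cycle of $\W(N)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:uncross}
If $(s,t)$ and $(s',t')$ are independent, then the optimal set for $s$ and
$t$ does not separate $s'$ and $t'$.
\end{lemma}

\begin{proof}
Let $Y$ be optimal for $s$ and $t$, and let $X$ be optimal for $s$ and
$s'$. By independence, $X$ separates neither $s,t$ nor $s',t'$. So $X$
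contains one of the two pairs and misses the other. If $Y$ separates both
pairs, then $X\cap Y$ separates the pair inside $X$ and $X\cup Y$
separates the pair outside $X$. Submodularity of $c$ gives the
contradiction
\[
\mu(s,t)+\mu(s',t')\le c(X\cap Y)+c(X\cup Y)\le c(X)+c(Y)
<\mu(s',t')+\mu(s,t).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:batch}]
Let $(s_1,t_1),\ldots,(s_k,t_k)$ be the pairs. Draw independent uniform
integers $g_1,\ldots,g_k$ from a polynomially large range
$\{1,\ldots,Q\}$. The sides of the triangles of $N$ form a connected
subgraph of $G$ that contains all the pairs. Take a spanning tree of it,
and send $g_i$ units of flow along the tree path $\pi_i$ from $s_i$ to
$t_i$. Subtree sums give the net flow on all tree edges in $O(|N|)$ time.

For each tree edge, choose a half of its dual edge that lies in $H[N]$.
Label each direction of this half by the net flow that crosses it from
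left to right. All other labels are zero. The label sum of a cycle $W$ is
\[
\sigma(W)=\sum_{j=1}^k\omega_j(W)\,g_j,
\]
where $\omega_j(W)$ is the signed number of crossings of $W$ and $\pi_j$.
Compute $\sigma(W)$ for all $W\in\W(N)$ by
Lemma~\ref{lem:list}(\ref{list:labels}). For each $i$, output the least
weight of a cycle $W\in\W(N)$ with $\sigma(W)=\pm g_i$. Sorting the labels
does this within the time bound.

The simple cycle $C(s_i,t_i)$ is in $\W(N)$ and has $\omega_i=\pm1$. By
Lemma~\ref{lem:uncross}, it has $\omega_j=0$ for all $j\ne i$. So the
$i$-th output is at most $\mu(s_i,t_i)$. A lighter cycle $W\in\W(N)$ has
even $\omega_i(W)$ by Lemma~\ref{lem:duality}. Once the other $g_j$ are
fixed, at most two values of $g_i$ satisfy $\sigma(W)=\pm g_i$. The list
was built before the $g_j$ were drawn, so a union bound over $W$ and $i$
completes the proof.
\end{proof}

\section{Pieces and their distance tables}\label{sec:pieces}

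Lemma~\ref{lem:decomposition} is proved in \S\ref{sec:split} by the usual
alternation of separators (cf.~\cite{FR,KMS}). We give the proof because
our pieces have to be connected in the dual. Known results on distance
tables are stated in \S\ref{sec:monge} and applied to holes in
\S\ref{sec:holes}.

\subsection{Splitting a piece}\label{sec:split}

We use the theorem of Miller~\cite{Miller} in the following form. Suppose
that an $r$-node $2$-connected plane graph has faces of size $O(1)$, which
carry nonnegative loads of total $L$, none exceeding $2L/3$. Then a simple
cycle with $O(\sqrt r)$ edges and load at most $2L/3$ on each side can be
found in $O(r)$ time.

\begin{lemma}\label{lem:split}
Let $R$ be a piece with $|R|\ge2$ whose triangles carry loads between $0$
and $3$, of total $L$. It takes $O(|R|)$ time to partition $R$ into two
pieces that share $O(\sqrt{|R|})$ sides and have load at most $3L/4+3$
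each.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the adjacency graph of the triangles of $R$. It is a
connected plane graph of degree at most three. If $L\le12$, split off a
leaf of a spanning tree of $\Gamma$. If a bridge of $\Gamma$ has load at
least $L/4$ on both sides, split at this bridge.

Otherwise, direct every bridge toward its heavier side. Some
$2$-edge-connected component $\Gamma_0$ has no outgoing bridge, so each
part of $\Gamma$ hanging from $\Gamma_0$ has load less than $L/4$. If
$\Gamma_0$ were a single node, we would have $L<3L/4+3$, contrary to
$L>12$. By the degree bound, $\Gamma_0$ is therefore $2$-connected, and at
most one part hangs from each of its nodes. Add the load of each part to
the node from which it hangs. No node then has load above $L/2$.

The dual of $\Gamma_0$, with each edge subdivided, is $2$-connected and
has faces of size at most six. Miller's theorem gives a simple cycle in
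it. The two sides of this cycle are connected subgraphs of $\Gamma_0$.
Each hanging part joins the side of its node.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decomposition}]
Apply Lemma~\ref{lem:split} recursively, using three kinds of loads in
rotation according to the depth:
\begin{enumerate}
\item each triangle has load one;
\item each side counted by $b(R)$ adds one to its triangle in $R$;
\item each hole of $R$ adds one to a triangle of $R$ adjacent to it.
\end{enumerate}
The first kind makes the height $O(\log n)$. Hence
$\sum_R|R|=O(n\log n)$, and the running time has the same bound.

Let $R$ have children $R_1$ and $R_2$. One hole of $R_1$ consists of $R_2$
and the holes of $R$ adjacent to $R_2$. The other holes of $R_1$ are the
holes of $R$ not adjacent to $R_2$. Thus, if $R$ has $h$ holes, then $R_1$
has at most $h+1$, and at most $3h/4+4$ after a split of the third kind.
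So every piece has $O(1)$ holes.

We have $b(R_i)=a_i+O(\sqrt{|R|})$, where $a_1+a_2=b(R)$. Always
$a_1^2+a_2^2\le b(R)^2$, and a split of the second kind gives
$a_1^2+a_2^2\le\frac34b(R)^2+3b(R)$. Let $\beta_\ell$ be the Euclidean
norm of the vector of values $b(R)$ at depth $\ell$. At each depth, both
$\sum|R|$ and $\sum b(R)$ are $O(n)$. By the triangle inequality,
$\beta_{\ell+1}\le\beta_\ell+O(\sqrt n)$ and
$\beta_{\ell+3}\le\frac{\sqrt3}{2}\beta_\ell+O(\sqrt n)$. Therefore
$\beta_\ell^2=O(n)$ at every depth.
\end{proof}

\subsection{Dense distance graphs}\label{sec:monge}

The \emph{table}, or dense distance graph, of a set $B$ of nodes in a
graph $J$ is the complete directed graph on $B$, without loops, weighted
by distances in $J$. We use the terminology of~\cite[\S5.2]{LL}. A
\emph{Monge unit} is a weighted directed graph satisfying
\[
w(u_1v_1)+w(u_2v_2)\le w(u_1v_2)+w(u_2v_1)
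\]
in one of two senses. A \emph{cyclic} unit is complete, and the inequality
holds for distinct $u_1,u_2,v_2,v_1$ in cyclic order. A \emph{bipartite}
unit has all edges from one ordered set to another, and the inequality
holds for $u_1<u_2$ and $v_1<v_2$. A \emph{Monge decomposition} of a graph
is a family of units whose union, keeping the lightest of any parallel
edges, is that graph. Its \emph{size} is the total number of nodes of its
units. The table of nodes on one face of a connected bidirected plane
graph is a cyclic unit, because paths with interleaved ends must meet.

\begin{lemma}[Klein~\cite{Klein}, Mozes and Wulff-Nilsen~\cite{MW}]
\label{lem:table}
Let $J$ be an $r$-node connected bidirected plane graph with positive
weights, and let $B$ consist of $b$ nodes of degree one lying on $O(1)$
faces. It takes $O((r+b^2)\log r)$ time to fix a shortest path for each
ordered pair in $B$ and to compute the table of $B$ with a Monge
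decomposition of size $O(b)$. Given labels on the edges of $J$, the label
sums of all fixed paths can be computed within the same bound.
\end{lemma}

See also~\cite[Lemma~5.3]{LL}. Very heavy edges between consecutive nodes
of $B$ on each face put $J$ in the form assumed in~\cite{MW}. For the last
sentence of the lemma, recall that Klein's algorithm describes the
shortest-path trees from all nodes of a face by $O(r)$ edge exchanges. We
replay these exchanges in a dynamic tree~\cite{ST} that stores the labels,
and read each path sum in $O(\log r)$ time.

\begin{lemma}\label{lem:monge}
Suppose that a Monge decomposition of size $m$ is given for a strongly
connected graph with nonnegative weights.
\begin{enumerate}
\item\label{monge:dijkstra}
\textup{(\cite{FR,KMNS}; see~\cite[Lemma~5.4]{LL})} A shortest-path tree
from any node can be computed in $O(m\log^2 m)$ time.
\item\label{monge:minima}
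Let $Y$ and $Z$ be node sets with offsets $\alpha(y)$ and $\beta(z)$.
Among the edges $yz$ from $Y$ to $Z$, one minimizing
$\alpha(y)+w(yz)+\beta(z)$ can be found for every $y\in Y$ and for every
$z\in Z$ in overall $O(m\log m)$ time.
\end{enumerate}
\end{lemma}

For Statement~\ref{monge:minima}, repeated halving splits the cyclic units
into bipartite units of total size $O(m\log m)$. Offsets and restriction
to subsets preserve the Monge inequality, so the linear-time matrix search
of~\cite{SMAWK} applies to each unit.

\subsection{Distances outside a piece}\label{sec:holes}

The \emph{cells} of a nonleaf piece $M\in\T$ are its two children and its
holes. They partition the triangles. Let $Z(M)$ consist of the boundary
nodes of the two children, and let $z(M)=|Z(M)|$. Distinct holes of $M$
are not adjacent, so $Z(M)$ contains the boundary nodes of every cell.
Note that $z(M)^2\le2b(M_1)^2+2b(M_2)^2$ for the children $M_1$ and $M_2$.
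The \emph{table of a cell} $K$ is the table of its boundary nodes in
$H[K]$.

\begin{lemma}\label{lem:cells}
It takes overall $O(n\log^3 n)$ time to obtain, for each nonleaf $M\in\T$,
the tables of its cells with Monge decompositions of linear size, the
table of $Z(M)$ in $H$, and a fixed shortest path for each entry. Given
labels as in Lemma~\ref{lem:list}(\ref{list:labels}), the label sums of
the fixed paths for all $M$ in the subtree of $N$ can be computed in
$O(\size(N)\log n)$ time.
\end{lemma}

\begin{proof}
The boundary nodes of a piece $R$ lie on the $O(1)$ faces of $H[R]$ that
contain its holes, so Lemma~\ref{lem:table} handles the children. If $K$
is a hole, then both $K$ and its complement are connected. Hence their
common sides form a simple cycle of $G$, and the boundary nodes of $K$ lie
on one face of $H[K]$ in the order of this cycle. The table of $K$ is thus
a single cyclic unit.

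We compute the remaining tables from the root down. Suppose that the
tables of the cells of $M$ are known. Their union preserves the distances
in $H$ between the nodes of $Z(M)$. We apply
Lemma~\ref{lem:monge}(\ref{monge:dijkstra}) to it from every node of
$Z(M)$. Each child of $M$ has exactly one hole that is not a hole of $M$,
and this hole is a union of cells of $M$. We obtain its table in the same
way from the tables of these cells. This takes $O(z(M)^2\log^2 n)$ time.
We store all these shortest-path trees. Replacing each tree edge by its
fixed path defines the new fixed paths.

Now let labels be given. The fixed paths in the holes of $N$ use no edge
of $H[N]$, so their label sums are zero. We go down from $N$. At $M$, the
sums for the holes are already known, and Lemma~\ref{lem:table} gives the
sums for the children in $O((|M|+z(M)^2)\log n)$ time. Traversing the
stored trees gives, in $O(z(M)^2)$ time, the sums for the table of $Z(M)$
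and for the new holes of the children.
\end{proof}

\section{Separating cycles via antipodal pairs}\label{sec:antipodal}

This section proves Lemma~\ref{lem:list}. The structural property of
$C(s,t)$ is established in \S\ref{sec:tokens}, the lists are built in
\S\ref{sec:build}, and their completeness is shown in
\S\ref{sec:complete}.

\subsection{Antipodal pairs}\label{sec:tokens}

Let $C=C(s,t)$. For nodes $u$ and $v$ of $C$, let $C[u,v]$ be the simple
$uv$-path along $C$, which is a single node if $u=v$. It is \emph{tight}
if it is the only shortest $uv$-path of $H$. Every subpath of a tight path
is tight. A node $x$ and an edge $uv$ of $C$ are \emph{antipodal} if
$C[x,u]$ and $C[v,x]$ are both tight.

\begin{lemma}\label{lem:tight}
For any distinct nodes $u$ and $v$ of $C$, at least one of $C[u,v]$ and
$C[v,u]$ is tight.
\end{lemma}

\begin{proof}
Otherwise there is a $uv$-path $P\ne C[u,v]$ no heavier than $C[u,v]$ and
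a $vu$-path $P'\ne C[v,u]$ no heavier than $C[v,u]$. Consider the four
cycles formed by one of $C[u,v]$ and $P$ followed by one of $C[v,u]$ and
$P'$. Each of the four paths occurs in two of them, so an even number of
these cycles are odd. Hence a second one is odd besides $C$. It is no
heavier than $C$, so it equals $C$ by Lemma~\ref{lem:duality}. Since $C$
is simple, this forces $P=C[u,v]$ or $P'=C[v,u]$, a contradiction.
\end{proof}

The next lemma is a discrete relative of the fact that a continuous
function on a circle takes equal values at two antipodes.

\begin{lemma}\label{lem:antipodal}
Give each edge of $C$ an integer height, not all heights being equal. Then
there are an antipodal node $x$ and edge $e$ such that the two edges of
$C$ at $x$ have distinct heights $i<i'$ and the height of $e$ lies in
$[i,i']$.
\end{lemma}

\begin{proof}
Suppose first that removing some edge $e$ from $C$ leaves a tight path.
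Then every node of $C$ is antipodal to $e$. Take for $x$ an end of the
maximal subpath of constant height that contains $e$. We may therefore
assume that no tight subpath of $C$ misses only one edge.

Call two distinct edges of $C$ \emph{opposite} if both paths left by
removing them are tight. Opposite edges exist. Indeed, take any node $y$,
let $C[y,u]$ be the longest tight subpath starting at $y$, and let $uv$ be
the next edge. By our assumption $v\ne y$. Since $C[y,v]$ is not tight,
Lemma~\ref{lem:tight} shows that $C[v,y]$ is tight. Its last edge is
opposite to $uv$.

Put two tokens on opposite edges $e$ and $f$, and let $u$ and $v$ be the
heads of $e$ and $f$, respectively. By Lemma~\ref{lem:tight} and symmetry,
we may assume that $C[u,v]$ is tight. Move the token from $f$ across $v$
to the next edge $f'$. By our assumption $f'\ne e$. The path from $v$ to
the tail of $e$ is tight because $e$ and $f$ are opposite. It follows that
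$v$ is antipodal to $e$, and that $e$ and $f'$ are opposite.

We can thus move the tokens forever. In each move, one token advances
across a node that is antipodal to the edge under the other token. The
tokens never meet, so both travel around $C$ infinitely often.

Suppose that the lemma fails. Then in each move, the moving token either
keeps its height, or has its old and new heights strictly on the same side
of the other token's height. So the sign of the difference between the two
heights never changes. Some move changes a height, so this sign is not
zero. One token is therefore always strictly lower than the other. This is
impossible, since that token visits an edge of maximum height.
\end{proof}

\subsection{Building the lists}\label{sec:build}

Let $M\in\T$ be a nonleaf piece and let $K$ be a cell of $M$. We associate
with $K$ a set of $O(1)$ functions $\chi$ from the edges of $H[K]$ to
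$\mathbb Z_2$, called its \emph{twists}, and with each twist a plane graph
$K^\chi$.
\begin{itemize}
\item
The zero function is a twist. Its graph $K^0$ is $H[K]$, in which we write
$(u,0)$ for node $u$.
\item
If $K$ is a child of $M$, then every two distinct faces of $H[K]$ that
contain holes of $K$ give a twist. Join the two faces by a simple path in
the dual of $H[K]$. Let $\chi$ be one on the edges crossed by this path,
in both directions, and zero elsewhere. The graph $K^\chi$ has nodes
$(u,\alpha)$ with $\alpha\in\mathbb Z_2$. Each edge $uv$ gives edges of
weight $w(uv)$ from $(u,\alpha)$ to $(v,\alpha+\chi(uv))$.
\end{itemize}
In the second case, $K^\chi$ is drawn by slitting two copies of the sphere
along the dual path and gluing them crosswise, which again gives a sphere.
It is connected, since some cycle of $H[K]$ separates the two faces. Each
face of $H[K]$ lifts to one or two faces. So the set $B^\chi$ of copies of
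the boundary nodes of $K$ lies on $O(1)$ faces, and Lemma~\ref{lem:table}
applies to it. For $\chi=0$ we use the table from Lemma~\ref{lem:cells}.

For each $x\in Z(M)$, define an undirected bipartite graph $F(x,K,\chi)$
on a left copy and a right copy of $B^\chi$. For distinct
$(y,\alpha),(z,\beta)\in B^\chi$, it has an edge between the left copy of
$(y,\alpha)$ and the right copy of $(z,\beta)$. This edge
\emph{represents}, and has the weight of, the cycle that consists of
\begin{enumerate}
\item the fixed shortest $xy$-path of $H$,
\item the projection to $H[K]$ of the fixed shortest path of $K^\chi$ from
$(y,\alpha)$ to $(z,\beta)$, and
\item the fixed shortest $zx$-path of $H$.
\end{enumerate}
The first path is a single node if $x=y$, and likewise for the third. Let
$\W_0(M)$ consist of the following cycles, over all cells $K$ of $M$ and
all twists $\chi$ of $K$:
\begin{itemize}
\item[(a)] for each $x\in Z(M)$, the cycles represented by the edges of a
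minimum spanning forest of $F(x,K,\chi)$;
\item[(b)] if $\chi\ne0$, a lightest simple cycle of $H[K]$ that separates
the two faces defining $\chi$.
\end{itemize}
Let $\W(N)$ be the union of $\W_0(M)$ over the nonleaf pieces $M$ in the
subtree of $N$. Since $|\W_0(M)|=O(z(M)^2)$, we have
$|\W(N)|=O(\size(N))$. Shortest paths are simple, so each cycle has $O(n)$
edges.

\begin{lemma}\label{lem:time}
All lists $\W_0(M)$ can be computed in overall $O(n\log^4 n)$ time, and
Statement~\ref{list:labels} of Lemma~\ref{lem:list} holds.
\end{lemma}

\begin{proof}
The tables of the graphs $K^\chi$ with $\chi\ne0$ cost
$O((|M|+z(M)^2)\log n)$ time. A cycle of type~(b) is the better of two
minimum cuts between two given nodes in the dual of $H[K]$, one in each
direction. It is found in $O(|M|\log n)$ time~\cite{BK}.

For type~(a) we run the $O(\log n)$ phases of Bor\r{u}vka's algorithm. The
weights of $F(x,K,\chi)$ are the entries of the table of $B^\chi$ plus one
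offset for each end. We break ties by the indices of the two ends, which
amounts to adding offsets of lower order. A phase has to find the lightest
edge leaving each current component. Number the components. The ends of
such an edge lie in components whose numbers differ in some bit. For each
bit position and each bit value, apply
Lemma~\ref{lem:monge}(\ref{monge:minima}) to the left nodes having this
value and the right nodes having the other value. A phase takes
$O(z(M)\log^2 n)$ time, so all forests for $M$ take $O(z(M)^2\log^3 n)$
time. Summing over $M$ with Lemma~\ref{lem:decomposition} gives the first
claim.

Given labels, Lemmas~\ref{lem:table} and~\ref{lem:cells} provide the label
sums of all fixed paths for the subtree of $N$ in $O(\size(N)\log n)$
time. An edge of $K^\chi$ takes the label of its projection. The label sum
of a cycle of type~(a) is the sum of three known numbers. The $O(1)$
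cycles of type~(b) in $\W_0(M)$ are stored explicitly and are summed in
$O(|M|)$ time.
\end{proof}

\subsection{Proving Lemma~\ref{lem:list}}\label{sec:complete}

\begin{proof}[Proof of Lemma~\ref{lem:list}]
By Lemma~\ref{lem:time}, only Statement~\ref{list:complete} remains. Let
$s$ and $t$ straddle $N$, and let $C=C(s,t)$. By Lemma~\ref{lem:duality},
it suffices to find an odd cycle in $\W(N)$ of weight at most $w(C)$.

Let $A_0\subset\cdots\subset A_p$ be the pieces of $\T$ that contain the
home of $s$, from the leaf up to the child of $N$. Define
$B_0\subset\cdots\subset B_q$ in the same way for $t$. Let
$K_1,K_2,\ldots$ be the sequence
\[
A_0,\ A_1\setminus A_0,\ \ldots,\ A_p\setminus A_{p-1},\quad
\text{the holes of $N$ in any order},\quad
B_q\setminus B_{q-1},\ \ldots,\ B_1\setminus B_0,\ B_0.
\]
These sets partition the triangles. Let $M_j=N$ if $K_j$ is a hole of $N$,
and otherwise let $M_j$ be the parent of $K_j$ in $\T$. Then $K_j$ is a
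cell of $M_j$, and $\W_0(M_j)\subseteq\W(N)$. We use two claims.

\begin{quote}\em
Claim 1. If $x$ is the midpoint between a triangle of $K_i$ and a triangle
of $K_{i'}$, where $i<i'$ and $i\le j\le i'$, then $x\in Z(M_j)$.
\end{quote}
If $j=i$ or $j=i'$, then $x$ is a boundary node of the cell $K_j$. So let
$i<j<i'$. If $K_j=A_k\setminus A_{k-1}$, then $K_i$ lies inside $A_{k-1}$
and $K_{i'}$ lies outside it. Thus $x$ is a boundary node of $A_{k-1}$,
which is a child of $M_j$. The case $K_j=B_k\setminus B_{k-1}$ is
symmetric. If $K_j$ is a hole of $N$, then $K_i$ is a hole or lies in
$A_p$, and $K_{i'}$ is a hole or lies in $B_q$. They are not both holes,
since they are adjacent. So $x$ is a boundary node of $A_p$ or $B_q$.

\begin{quote}\em
Claim 2. For each $j$ there are a twist $\chi$ of $K_j$ and a function
$\phi$ from the nodes of $H[K_j]$ to $\mathbb Z_2$ such that every
$yz$-path $P$ of $H[K_j]$ satisfies
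$\parity(P)=\chi(P)+\phi(y)+\phi(z)$.
\end{quote}
Here $\chi(P)$ is the sum of $\chi$ along $P$. Since $H[K_j]$ is
connected, it is enough to choose $\chi$ so that $\parity$ and $\chi$
agree on all simple cycles of $H[K_j]$. If $K_j$ is a single triangle,
then $H[K_j]$ is a star and $\chi=0$ works. Otherwise the homes of $s$ and
$t$ are outside $K_j$. The face $s$ of $H$ lies in the face of $H[K_j]$
that contains the home of $s$, and likewise for $t$. If these two faces of
$H[K_j]$ coincide, then $\chi=0$ works. This includes the case that $K_j$
is a hole of $N$, because $N$ is connected and contains both homes. In the
remaining case, $K_j$ is a child of $M_j$ and the two faces contain holes
of $K_j$. We take the twist defined by these faces. Both $\parity$ and
$\chi$ then tell whether a simple cycle separates them.

\medskip\noindent
Case 1: $C$ lies in $H[K_j]$ for some $j$. Since $C$ is odd, the twist of
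Claim~2 is not zero, and $C$ separates its two faces. The cycle of
type~(b) for this twist is odd and no heavier than $C$.

\medskip\noindent
Case 2: $C$ lies in no $H[K_j]$. Each edge of $H$ has one triangle as an
end. Let its height be the index $j$ such that $K_j$ contains this
triangle. Take $x$ and $e$ from Lemma~\ref{lem:antipodal}, and let $j$ be
the height of $e$. The height changes at $x$, so $x$ is a midpoint, and
Claim~1 gives $x\in Z(M_j)$.

Let $P$ be the maximal subpath of $C$ of height $j$ that contains $e$. It
goes from a boundary node $y$ of $K_j$ to another boundary node $z$, and
$x$ is not an internal node of $P$. Therefore $C$ consists of $C[x,y]$,
$P$, and $C[z,x]$. Since $x$ and $e$ are antipodal, $C[x,y]$ and $C[z,x]$
are subpaths of tight paths. So they are the fixed shortest paths between
their ends.

Take $\chi$ and $\phi$ from Claim~2, and let $P_{uv}$ denote the fixed
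shortest $uv$-path of $H$. Color the nodes of $F=F(x,K_j,\chi)$ with
elements of $\mathbb Z_2$ as follows:
\[
\text{left $(u,\alpha)$ gets }\parity(P_{xu})+\phi(u)+\alpha,
\qquad
\text{right $(v,\beta)$ gets }\beta+\phi(v)+\parity(P_{vx}).
\]
A path of $K_j^\chi$ from $(u,\alpha)$ to $(v,\beta)$ projects to a path
on which $\chi$ sums to $\alpha+\beta$. By Claim~2, an edge of $F$
represents an odd cycle if and only if its ends have different colors.

Path $P$ lifts to a path of $K_j^\chi$ from $(y,0)$ to $(z,\chi(P))$.
Hence the edge of $F$ between left $(y,0)$ and right $(z,\chi(P))$ has
weight at most $w(C)$. The colors of its ends sum to $\parity(C)=1$. The
minimum spanning forest connects these two ends by a path none of whose
edges is heavier than $w(C)$. Some edge of this path has ends of different
colors. It represents an odd cycle in $\W_0(M_j)$ of weight at most
$w(C)$.
\end{proof}

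\section{Concluding remarks}\label{sec:remarks}

All pairwise connectivities of a directed planar graph, and with them its
$k$-edge-connected components for every $k$, can be computed in
$O(n\log^5 n)$ time. We have not tried to minimize the exponent of the
logarithm, and Theorem~\ref{thm:main} does not improve the time for
finding a single minimum cut. Whether that problem can be solved in linear
time for real weights is left open here.

Our algorithm is Monte Carlo. Once the weights have been perturbed, the
lists are built deterministically, but we do not know how to answer a
batch of independent pairs without random labels. It is also natural to
ask for an extension to graphs of bounded genus. There the dual of an
optimal cut may consist of several cycles, so Lemma~\ref{lem:tight} does
not apply as it stands.

\end{document}
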